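\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.05in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{problem}{Problem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\sB}{\mathscr B}
\newcommand{\fa}{\mathfrak a}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\Div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Large transonic flows for the Euler-Poisson system]{Zero viscosity limit and large transonic solutions for the steady Euler-Poisson system in two dimensional nozzles}
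\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the existence of weak solutions of the steady irrotational Euler-Poisson system in two dimensional nozzles for adiabatic exponents $1<\gamma<3$. The data need not be close to a background state, and the Mach number is not restricted. The solutions are zero viscosity limits of the viscous system of Gamba and Morawetz, whose convergence has been an open problem. Stagnation, vacuum and unbounded flow angles are allowed. The limit carries a positive current, its shocks are compressive, and it takes the prescribed outflow velocity where it leaves the nozzle subsonically. In de Laval nozzles with a narrow throat it has both subsonic and supersonic regions. The main ingredients are an entropy identity for the viscous system, a weighted estimate near vacuum, and a reduction of Young measures that starts only from entropies which are regular at stagnation.
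\end{abstract}
\maketitle

\section{Introduction}

The steady irrotational motion of electrons in a semiconductor device or a plasma is described by the Euler-Poisson system
\begin{equation}\label{EP}
\Div(\rho\nabla\vp)=0,\qquad \tfrac12|\nabla\vp|^2+h(\rho)=\Phi-\vp/\tau,\qquad \Delta\Phi=\rho-b(x).
\end{equation}
Here $\rho$ is the density, $\nabla\vp$ is the velocity, $b>0$ is the doping profile, and $\tau\in(0,\infty]$ is the relaxation time. The Bernoulli constant has been absorbed into the electric potential $\Phi$. For the pressure $\rho^\gamma/\gamma$, the enthalpy is $h(\rho)=\rho^{\gamma-1}/(\gamma-1)$ and the sound speed is $c(\rho)=\rho^{(\gamma-1)/2}$. With $\tau=\infty$, \eqref{EP} is the isentropic irrotational case of the system studied by Bae, Duan and Xie in \cite{BDX}. The equation for $\vp$ is elliptic where $|\nabla\vp|<c(\rho)$ and hyperbolic where $|\nabla\vp|>c(\rho)$.

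In one dimension, transonic solutions were obtained by vanishing viscosity in \cite{G92}. Their structure and stability were analyzed in \cite{LX,LRXX}. The multidimensional theory is perturbative. It covers subsonic flows with small current \cite{DM}, and flows near symmetric subsonic \cite{BDX,BDX16,BDX26}, supersonic \cite{BDXX} or smooth transonic \cite{BDX25} states.

A program for large transonic flows was started by Gamba and Morawetz \cite{GM}. They added a viscous term proportional to $\Delta\vp$ to the Bernoulli law, and constructed two dimensional solutions whose density, speed and electric field are bounded independently of the viscosity; see also \cite{G97}. The passage to zero viscosity was left open, and is recorded as an open problem in \cite{BDX}.

The known compactness theorems do not apply to this limit, even without an electric field. Morawetz \cite{M85,M95} assumed that the approximate solutions stay away from stagnation and vacuum and have bounded flow angle. Chen, Slemrod and Wang \cite{CSW} excluded vacuum by means of a different viscosity, but kept the other two assumptions. The results of \cite{CDSW} concern subsonic-sonic flows, and those of Chen, Giron and Schulz \cite{CGS} concern supersonic flows with $\gamma=3$. Moreover, the invariant regions of \cite{CSW,CGS} rely on a constant Bernoulli function.

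In this paper we prove that uniformly bounded solutions of the Gamba-Morawetz system are strongly compact for $1<\gamma<3$, with no assumption on stagnation, vacuum or the flow angle in the limit (Theorem \ref{T2}). We then construct such solutions in a nozzle, and determine the current, the shocks and the exit behavior of their limit (Theorem \ref{T1}). To our knowledge, this is the first existence theorem for multidimensional transonic Euler-Poisson flows that is not perturbative.

There are three main ideas.

First, $\Delta\vp\log|\nabla\vp|$ is a divergence when $\vp$ has no critical point. Together with the continuity equation, this extends the entropy of \cite{OHW,M85} to the viscous system and yields the dissipation estimate.

Second, only half of Chaplygin's separated entropies are regular at stagnation. We show that the commutation relation for this half forces the Young measure to have all exponential moments in the flow angle and in the logarithm of the speed. The other half is then recovered by analytic continuation. The reduction is finished with entropies of large frequency, in the spirit of DiPerna \cite{Di}, Serre \cite{Se} and Morawetz.

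Third, the entropy contains the flow angle, for which we have no bound. We identify its limit near a shock or the exit by using the injectivity of the map formed by the potential and the stream function.

Section \ref{S2} states the problem and Theorem \ref{T1}. Section \ref{S3} introduces the viscous system, states Theorem \ref{T2}, and reduces it to three propositions. These are proved in Sections \ref{S4} and \ref{S5}. Theorem \ref{T1} is proved in Section \ref{S6}.

\section{The Problem and Main Results}\label{S2}

Let $\N=(0,L)\times(0,1)$, with entrance $\Gamma_0=\{0\}\times[0,1]$, exit $\Gamma_L=\{L\}\times[0,1]$ and walls $\Gamma_w=(0,L)\times\{0,1\}$. A \emph{nozzle} is a domain $\Omega=\mathfrak f(\N)$, where $\mathfrak f$ is conformal and injective on $\overline\N$, and $\lambda=|\mathfrak f'|$ satisfies $\log\lambda\in C^1(\overline\N)$. The flat nozzle of \cite{BDX} has $\lambda=1$. We use the same symbols for sets and functions on $\Omega$ and for their pull-backs to $\N$.

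The \emph{data} are $\gamma$, $\Omega$, and functions $b\in L^\infty(\Omega)$, $\Phi_{bd}\in C^2(\Gamma_0\cup\Gamma_L)$, $g\in C^1(\Gamma_L)$ such that
\begin{equation}\label{data}
\inf b>0,\quad \Phi_{bd}>0,\quad \partial_{x_2}\Phi_{bd}=0\ \text{at the corners},\quad 0<g<\Big(\frac{2(\gamma-1)}{\gamma+1}\Phi_{bd}\Big)^{1/2}.
\end{equation}
The last condition says that $g$ is a subsonic speed.

\begin{problem}\label{P}
Solve \eqref{EP} in $\Omega$ with
\begin{equation}\label{BC}
\vp=0\ \text{on }\Gamma_0,\qquad \Phi=\Phi_{bd}\ \text{on }\Gamma_0\cup\Gamma_L,\qquad \rho\,\partial_n\vp=\partial_n\Phi=0\ \text{on }\Gamma_w,
\end{equation}
and with $\partial_n\vp=g$ on the part of $\Gamma_L$ where the gas flows out subsonically.
\end{problem}

A \emph{weak solution} of \eqref{EP}, \eqref{BC} is a triple $0\le\rho\in L^\infty$, $\vp\in W^{1,\infty}$, $\Phi\in\bigcap_{p<\infty}W^{2,p}$ with the following properties. The last two equations of \eqref{EP} hold a.e. The boundary conditions for $\Phi$ and the condition $\vp|_{\Gamma_0}=0$ hold pointwise. Finally, $\int\rho\nabla\vp\cdot\nabla\eta=0$ for all Lipschitz $\eta$ vanishing on $\Gamma_0\cup\Gamma_L$. The \emph{current} $J$ is the value of this integral when $\eta=0$ on $\Gamma_0$ and $\eta=1$ on $\Gamma_L$.

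Limits of $\nabla\vp$ at a point are understood in the $L^1$ mean over shrinking half discs. A \emph{shock point} is a point of $\Omega$ at which $(\rho,\nabla\vp)$ has distinct limits $(\rho^\pm,u^\pm)$ on the two sides of a line, with $\rho^-u^-\cdot n>0$. Here $n$ is the unit normal pointing to the $+$ side.

\begin{theorem}\label{T1}
Let $1<\gamma<3$ and assume \eqref{data}. There is $\tau_0<\infty$, depending on the data, such that for every $\tau\in[\tau_0,\infty]$ the following hold.
\begin{itemize}
\item[(a)] (Existence) The problem \eqref{EP}, \eqref{BC} has a weak solution with $J>0$. It is the a.e.\ limit of solutions of the viscous system \eqref{V} below.
\item[(b)] (Entropy condition) At $\mathcal H^1$-a.e.\ shock point of this solution,
\[
u^-\cdot n>c(\rho^-),\qquad u^+\cdot n<c(\rho^+),\qquad\rho^+>\rho^-.
\]
\item[(c)] (Exit condition) At $\mathcal H^1$-a.e.\ point of $\Gamma_L$ where $\nabla\vp$ has a subsonic limit $u$ with $u\cdot n>0$, one has $u\cdot n=g$. Here $n$ is the outer normal.
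\item[(d)] (Transonic flows) Let $\tau=\infty$ and let $b,\Phi_{bd},g$ be fixed constants. Let $\Omega$ be the de Laval nozzle given by $\mathfrak f(z)=\ve\sinh(z-\frac{L+i}2)$, where $\ve\cosh\frac L2=1$. If $\ve$ is small, then both $\{|\nabla\vp|<c(\rho)\}$ and $\{|\nabla\vp|>c(\rho)\}$ have positive measure.
\end{itemize}
\end{theorem}

\begin{remark}
One cannot require subsonic outflow with $\partial_n\vp=g$ on all of $\Gamma_L$, because the nozzle may choke. In {\rm(d)} this would give a lower bound for $J$ independent of $\ve$, whereas the throat allows only $J=O(\ve)$.
\end{remark}

\begin{remark}
We do not claim uniqueness, and we do not exclude vacuum, which counts as supersonic in {\rm(d)}. Part {\rm(b)} says nothing about jumps with zero mass flux, which are adjacent to vacuum. The restriction $\tau\ge\tau_0$ serves only to bound $\Phi-\vp/\tau$ from below.
\end{remark}

\section{Reformulation of the Problem}\label{S3}

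\subsection{The viscous system}
From now on all derivatives are taken in $\N$. Put $u=\nabla\vp$, $q=|u|$, $u^\perp=(-u_2,u_1)$ and $\sB=\Phi-\vp/\tau$. Then \eqref{EP} becomes
\begin{equation}\label{EPc}
\Div(\rho u)=0,\qquad \frac{q^2}{2\lambda^2}+h(\rho)=\sB,
\end{equation}
together with $\Delta\Phi=\lambda^2(\rho-b)$. Following \cite{GM}, we replace \eqref{EPc} by
\begin{equation}\label{V}
\Div(\rho u)=0,\qquad \fa\,\Delta\vp=w:=\frac{q^2}{2\lambda^2}+h(\rho)-\sB,\qquad \fa=\nu\,\fa_0(x,q)\max\Big(1,\frac\delta q\Big).
\end{equation}
Here $\nu>0$, and $\fa_0$ is a fixed positive locally Lipschitz function on $\overline\N\times[0,\infty)$. The Gamba-Morawetz system corresponds to $\delta=0$. We also allow a tiny $\delta>0$, which changes the viscosity on a set of vanishing measure and simplifies the construction of solutions.

\begin{theorem}\label{T2}
Let $1<\gamma<3$. For a sequence $\nu\to0$, let $(\rho,\vp,\sB)=(\rho^\nu,\vp^\nu,\sB^\nu)$ solve \eqref{V} with $\delta=\delta_\nu$, where $\vp\in C^1(\overline\N)\cap C^2(\N)$ and $\rho\in C(\overline\N)\cap W^{1,\infty}_{loc}(\N)$. Assume that, with $K_0$ independent of $\nu$,
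\begin{itemize}
\item[(H1)] $0<\rho\le K_0$, $\ 0<q\le K_0$, $\ K_0^{-1}\le\sB\le K_0$ and $|\nabla\sB|\le K_0$ in $\overline\N$;
\item[(H2)] $u_2=0$ on $\Gamma_w$, $\ u_1\ge0$ on $\Gamma_0\cup\Gamma_L$, and $h(\rho)\le\sB$ on $\Gamma_0$;
\item[(H3)] $\|D^2\vp\|_{L^2}\le K_0(1+\|\Delta\vp\|_{L^2})$;
\item[(H4)] $0\le\delta\le\nu$ and $|\{q<\delta\}|\le\nu$.
\end{itemize}
Then, along a subsequence, $\sB^\nu$ converges uniformly and $(\rho^\nu,\nabla\vp^\nu)$ converges a.e. The limit solves \eqref{EPc} weakly, with $\rho u_2=0$ on $\Gamma_w$.
\end{theorem}

No uniform lower bound on $\rho$ or $q$ is assumed. The boundary conditions enter only through (H2) and the standard elliptic estimate (H3). We do not use the existence theorem of \cite{GM}: viscous solutions with the boundary conditions of Problem \ref{P} are constructed in Section \ref{S6}.

\subsection{Framework for proof of Theorem \ref{T2}}
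Below, $\nu$ is small, and $C$, $c_0$ and the constants in $O(\cdot)$ are positive and independent of $\nu$. Set $\beta=1/(\gamma-1)>\frac12$ and fix $\alpha$ with $\max(0,1-\beta)<\alpha<\frac12$. For the speed $s$, normalized to be $1$ at vacuum, define
\[
R(s)=(1-s^2)_+^\beta,\qquad M^2=-\frac{sR'}{R}=\frac{2\beta s^2}{1-s^2},\qquad \sigma(s)=\int_{s_*}^s\frac{R(s')}{s'}\,ds',\qquad \K=\frac{1-M^2}{R^2}.
\]
Here $s_*=(2\beta+1)^{-1/2}$ is the sonic speed. Chaplygin's function $\K=\frac{1-(2\beta+1)s^2}{(1-s^2)^{2\beta+1}}$ is strictly decreasing on $[0,1)$, with $\K(0)=1$ and $\K(s_*)=0$.

\medskip
Step 1. By (H1) and (H2), $u=q(\cos\theta,\sin\theta)$ with a continuous real valued $\theta$ such that $|\theta|\le\pi/2$ on $\partial\N$.

\begin{proposition}\label{P1}
There is $K_1$ such that $h(\rho)\le\sB+K_1\nu^2$. Put $\tilde\sB=\sB+(K_1+1)\nu^2$, and define $\ell,\rho_0,s,r$ and $t\in[c_0\nu,1)$ by
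\[
\ell=\lambda(2\tilde\sB)^{1/2},\qquad h(\rho_0)=\tilde\sB,\qquad s=q/\ell,\qquad r=\rho/\rho_0=R(t).
\]
Let
\[
\mathsf D=\Delta\vp\,\log\frac st,\qquad Y=|u\cdot\nabla\theta|\,\Big|\int_{t^2}^{s^2}|1-z|^{-\alpha}dz\Big|.
\]
Then
\begin{equation}\label{est}
\int_\N\mathsf D_-\le C\nu,\qquad \int_\N|\mathsf D|+\nu|D^2\vp|^2+\frac{(s^2-t^2)^2}{\nu}+Y\le C.
\end{equation}
\end{proposition}

Step 2. Let $v=s(\cos\theta,\sin\theta)$. An \emph{entropy} is a vector $Q=Av^\perp-Bv$, where the pair $V=(A,B)(s,\theta)$ solves
\begin{equation}\label{ent}
sA_s=B_\theta,\qquad sB_s+A_\theta=M^2(A_\theta-B)\qquad(0<s<1).
\end{equation}
For $k\in\C\setminus\{0\}$ the separated solutions are
\begin{equation}\label{sep}
(A,B)=e^{ik\theta}\Big(a,\frac{Ra_\sigma}{ik}\Big),\qquad a_{\sigma\sigma}=k^2\K a .
\end{equation}
Chaplygin's solution (see \cite{Be}) is $a=s^kF_k(s^2)$, where $F_k(y)=\sum f_ny^n$ is the hypergeometric series with
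\[
f_0=1,\qquad \frac{f_{n+1}}{f_n}=\frac{n^2+(k-\beta)n-\beta k(k+1)/2}{(n+1)(n+k+1)},\qquad k\in\C':=\C\setminus\{-1,-2,\dots\}.
\]
The ratio is $1-(\beta+2)/n+O(n^{-2})$, so $f_n=O(n^{-\beta-2})$ locally uniformly in $k$. Also $f_1=-\beta k/2$. Hence $F_k$ and $G_k:=F_k+2yF_k'/k$ are holomorphic in $k\in\C'$ with values in $C[0,1]$, and
\begin{equation}\label{F2}
|F_k''(y)|\le C_k(1-y)^{-\alpha}.
\end{equation}
With $\zeta=\theta-i\log s$, the corresponding pair and entropy are
\[
V_k=e^{ik\zeta}\,(F_k,-iG_k)(s^2),\qquad Q_k=e^{ik\zeta}(F_kv^\perp+iG_kv).
\]
Summing the series for $k=0,1$, and letting $s\to1$ in \eqref{ent}, we find
\begin{equation}\label{val}
F_0=1,\qquad G_0=R,\qquad F_1(1)=\frac1{\beta+1},\qquad G_k(1)=-kF_k(1).
\end{equation}

Write $\langle\cdot\rangle$ for integration against a measure in $(s,\theta)$, and $Q\wedge Q'=Q_1Q_2'-Q_2Q_1'$ for the determinant of two vectors. We say that the measure \emph{commutes} on a family of entropies if
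\begin{equation}\label{com}
\langle Q\wedge Q'\rangle=\langle Q\rangle\wedge\langle Q'\rangle
\end{equation}
for all $Q,Q'$ in the complex span of the family and its conjugates.

By a diagonal argument, we may assume that for every $n\ge1$ the sequence $(s^\nu,\theta^\nu\bmod 2\pi n)$ generates a Young measure $\mu_{n,x}$. By \eqref{est}, it is supported in $[0,1]\times(\R/2\pi n\Z)$. The law of $v$ under $\mu_{n,x}$ does not depend on $n$.

\begin{proposition}\label{P2}
For a.e.\ $x$ and all $n$, the measure $\mu_{n,x}$ commutes on $\{Q_{j/n}\}_{j\ge0}$.
\end{proposition}

Step 3. The last ingredient does not involve the differential equations.

\begin{proposition}\label{P3}
For $n\ge1$ let $\mu_n$ be a probability measure on $[0,1]\times(\R/2\pi n\Z)$ which commutes on $\{Q_{j/n}\}_{j\ge0}$. If the law of $v$ under $\mu_n$ is independent of $n$, then this law is a Dirac mass.
\end{proposition}

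\begin{proof}[Proof of Theorem \ref{T2}]
By (H1) we may assume that $\sB^\nu$ converges uniformly. Propositions \ref{P2} and \ref{P3} show that $v^\nu$, and hence $u^\nu$, converges in measure. By \eqref{est}, $s^2-t^2\to0$ in $L^2$. So $\rho^\nu$ also converges in measure, and the limit satisfies the Bernoulli law. The weak form of the continuity equation passes to the limit by bounded convergence.
\end{proof}

\section{Proof of Propositions \ref{P1} and \ref{P2}}\label{S4}

\begin{proof}[Proof of Proposition \ref{P1}]
Step 1. \emph{Bound for the enthalpy.} Let $e=h(\rho)-\sB$. The continuity equation gives
\begin{equation}\label{e}
u\cdot\nabla e=-(\gamma-1)h(\rho)\Delta\vp-u\cdot\nabla\sB,\qquad \Delta\vp=\frac1\fa\Big(e+\frac{q^2}{2\lambda^2}\Big).
\end{equation}
Note that $c_0\nu\le\fa\le C\nu(q+\nu)/q$. If $K_1$ is large, then on $\{e>K_1\nu^2\}$
\[
u\cdot\nabla e\le-q\Big(\frac{c_0(K_1\nu^2+q^2)}{\nu(q+\nu)}-K_0\Big)<0 .
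\]
On the other hand, $\int_\N\Div\big(\rho(e-K_1\nu^2)_+u\big)\ge0$ by (H2). So this open set is empty.

The quantities in the proposition are now defined, and
\begin{equation}\label{st}
\tilde\sB\,(s^2-t^2)=w-(K_1+1)\nu^2 .
\end{equation}
Since $\operatorname{curl}u=0$ and $\Div(\rho u)=0$, we have $\Div u^\perp=0$ and
\begin{equation}\label{id}
u\cdot\nabla\theta=u^\perp\!\cdot\nabla\log(\ell s),\qquad u^\perp\!\cdot\nabla\theta=\Delta\vp-u\cdot\nabla\log(\ell s),\qquad u\cdot\nabla\log(\rho_0r)=-\Delta\vp .
\end{equation}

Step 2. \emph{The negative part of $\mathsf D$.} By \eqref{st}, $\mathsf D<0$ only if $0<w<(K_1+1)\nu^2$. In that case $0<\Delta\vp\le C\nu$ and $\mathsf D_-\le\frac12\Delta\vp\log(1+C\nu^2/q^2)$. This is at most $C\nu$ if $q\ge\nu$. It is also at most $C\nu$ if $e\le0$, because then $\Delta\vp\le Cq^2/\nu$. With $l=\log_+(\nu/q)$, it follows that
\[
\mathsf D_-\le C\nu+1_{e>0}\,l\,\Delta\vp .
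\]
By (H2), $\int\Div(\rho e_+lu)\ge0$. We expand the divergence with \eqref{e} and use $\rho h(\rho)\ge c_0$ on $\{e>0\}$. This gives
\[
\int_{e>0}l\,\Delta\vp\le C\int ql+C\nu^2\int|D^2\vp|\le C\nu,
\]
where the last step uses (H3) and $|\Delta\vp|\le C/\nu$. Thus $\int\mathsf D_-\le C\nu$.

Step 3. \emph{The entropy identity.} Define
\[
\Psi(r)=\frac r2\int_1^{1/r}\log(1-\xi^{1-\gamma})\,d\xi .
\]
Then $\Psi-r\Psi'=\log t$. Hence $\Psi$ is convex. It is continuous on $[0,1]$ and satisfies $-Cr^{(\gamma-1)/2}\le\Psi\le0$. Set
\begin{equation}\label{cE}
\cE=\big(\log s-1-\Psi(r)\big)u+\theta u^\perp .
\end{equation}
By \eqref{id},
\begin{equation}\label{divE}
\Div\cE=\mathsf D+S,\qquad S=-u\cdot\nabla\log\ell+(\Psi(r)-\log t)\,u\cdot\nabla\log\rho_0 .
\end{equation}

We bound $q|\log t|$ in three cases. If $s\le2t$, then $|\log t|\le|\log s|+\log2$. If $s\le\sqrt\nu$, then $q|\log t|\le C\sqrt\nu|\log\nu|$. Otherwise $\Delta\vp\ge c_0s^2/\nu$, so $q\log(s/t)\le C\sqrt\nu\,\mathsf D$. Therefore
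\begin{equation}\label{S}
|S|\le q|\nabla\log\lambda|+C_0\,q(1+|\log s|)|\nabla\sB|+C\sqrt\nu\,(\mathsf D_++|\log\nu|),
\end{equation}
where $C_0$ depends only on $\gamma$ and $\inf\sB$.

The field $\cE$ is uniformly bounded on $\partial\N$. Integrating \eqref{divE} and using Step 2 gives $\int|\mathsf D|\le C$. By \eqref{st}, $\mathsf D\ge c_0w^2/\fa$ wherever $|w|\ge2(K_1+1)\nu^2$. Hence $\int w^2/\fa\le C$. Now (H3) gives $\nu\int|D^2\vp|^2\le C$, and (H4) gives $\int w^2\le C\nu$. This proves \eqref{est} except for the term $Y$.

Step 4. \emph{A weighted estimate near vacuum.} Put $y=s^2$ and $\bar y=t^2$. Let $f(0)=0$ and $f'(y)=\chi(y)(|1-y|+\nu)^{-2\alpha}$, where the cut-off $\chi$ is $0$ for $y\le\frac14$ and $1$ for $y\ge\frac12$. Since $2\alpha<1$, both $f$ and $\nu f'$ are uniformly bounded on the range of $y$.

Let $\eta$ be a compactly supported cut-off with $|\nabla\eta|\le C/\nu$, equal to $1$ outside the boundary strip of width $\nu$. By Step 3, the integral of $|D^2\vp|$ over this strip is at most $C$. We test the identity
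\[
\Div\big(\nabla(q^2/2)-u\Delta\vp\big)=|D^2\vp|^2-(\Delta\vp)^2
\]
with $\nu\eta f(y)$. Here $\nabla(q^2/2)=\frac12\ell^2\nabla y+O(1)$. For $y\ge\frac14$ we have $\nu\Delta\vp=\varpi(x,y)(y-\bar y)+O(\nu^2)$, where $\varpi=\tilde\sB/\fa_0(x,\ell\sqrt y)$ is uniformly Lipschitz. After Young's inequality we obtain
\begin{equation}\label{bern}
c_0\nu\int\eta f'(y)|\nabla y|^2\le C+\int\eta\,\varpi f'(y)(y-\bar y)\,u\cdot\nabla y .
\end{equation}

We use the elementary inequality
\begin{equation}\label{elem}
\Big|\int_{y_1}^{y_2}|1-z|^{-p}dz\Big|\le C_p|y_1-y_2|\,\big(|1-y_1|+|y_1-y_2|\big)^{-p}\qquad(0<p<1).
\end{equation}
It shows that $\Pi(x,y,\bar y)=\int_{\bar y}^y\varpi(x,z)f'(z)(z-\bar y)\,dz$ satisfies
\[
|\Pi|+|\Pi_x|+(1-\bar y)|\Pi_{\bar y}|\le C|y-\bar y|.
\]
Since $1-\bar y=r^{\gamma-1}$, \eqref{id} gives $u\cdot\nabla\bar y=(\gamma-1)(1-\bar y)(\Delta\vp+O(1))$. So the last integrand in \eqref{bern} equals $\eta\Div(\Pi u)+O(1+|y-\bar y||\Delta\vp|)$. Its integral is bounded by Step 3. Thus
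\begin{equation}\label{bern2}
\nu\int\eta f'(y)|\nabla y|^2\le C .
\end{equation}

In the boundary strip, $Y\le C|D^2\vp|$. Where $y\le\frac12$, \eqref{elem} gives $Y\le C|y-\bar y||D^2\vp|$. Elsewhere $|u\cdot\nabla\theta|\le C(1+|\nabla y|)$ by \eqref{id}, and \eqref{elem} gives
\[
Y\le C\big(1+|y-\bar y|\,f'(y)^{1/2}|\nabla y|+\nu^{1-\alpha}|D^2\vp|\big).
\]
By Step 3 and \eqref{bern2}, $\int Y\le C$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P2}]
Fix $k>0$. Extend $F_k$ to $y>1$ as an affine function so that it remains $C^1$, and let $(A,B)=V_k$. Then $sA_s=B_\theta$ for all $s>0$. We omit the argument $\theta$ and define
\[
\tilde Q_k=A(s)u^\perp-B(t)u+Iu,\qquad I=\int_t^sA_\theta(s')\frac{ds'}{s'} .
\]
This field is uniformly bounded, and $\tilde Q_k-\ell Q_k(s,\theta)\to0$ in measure by \eqref{est}.

Put $P=sB_s+A_\theta$. Since $M^2(t)\,u\cdot\nabla\log t=-u\cdot\nabla\log r$, equations \eqref{ent} and \eqref{id} give
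\[
P(t)\,u\cdot\nabla\log t=(A_\theta-B)(t)\,\Delta\vp+O(1).
\]
Using \eqref{id} again, we find
\[
\Div\tilde Q_k=\big(A_\theta(s)-A_\theta(t)+I\big)\Delta\vp+ik\Big(\int_t^sP(s')\frac{ds'}{s'}\Big)u\cdot\nabla\theta+O(1).
\]
The coefficient of $\Delta\vp$ is $O(|\log(s/t)|)$. Also $|P(s)|\le Cs^2|1-s^2|^{-\alpha}$, by \eqref{ent} near $s=0$ and by \eqref{F2} elsewhere. Hence $|\Div\tilde Q_k|\le C(1+|\mathsf D|+Y)$, which is bounded in $L^1$. For $k=0$ we take $\tilde Q_0=u^\perp+iru$, whose divergence is bounded.

By Murat's lemma \cite{Mu}, a sequence bounded in $L^1$ and in $W^{-1,\infty}$ is precompact in $H^{-1}_{loc}$. The div-curl lemma \cite{Ta}, applied to the real and imaginary parts of the $\tilde Q_{j/n}$, now gives \eqref{com}.
\end{proof}

\section{Proof of Proposition \ref{P3}}\label{S5}

The number $\langle s^2R\rangle$ does not depend on $n$. We first treat the case where it vanishes.

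\subsection{Measures supported at stagnation and vacuum}
Suppose that $s\in\{0,1\}$ almost surely, and let $m$ be the mass of $\{s=1\}$. By \eqref{val} we can fix $n$ so that $F_k(1)\ne0$ for $k=1+1/n$. Then $Q_k=0$ at $s=0$, and $Q_k=F_k(1)e^{ik\theta}(v^\perp-ikv)$ at $s=1$. The latter is an entropy of the eikonal equation, cf.\ \cite{DKMO}.

Put $\omega=\theta-\theta'$, $\xi=\omega/2n$ and $N=2n+1$. With integrals over $\{s=s'=1\}$, the relation \eqref{com} for $Q_k,\overline{Q_k}$ reads
\begin{align*}
4km&=\iint(k+1)^2\cos((k-1)\omega)-(k-1)^2\cos((k+1)\omega)\,d\mu_nd\mu_n\\
&=4km^2-\frac2{n^2}\iint(N^2\sin^2\xi-\sin^2N\xi)\,d\mu_nd\mu_n .
\end{align*}
The last integrand is nonnegative and vanishes only for $\omega\in2\pi n\Z$. So either $m=0$, or $m=1$ and $\theta$ is constant. In both cases the law of $v$ is a Dirac mass.

From now on $\langle s^2R\rangle>0$. Set
\[
[f]=\frac{\langle s^2f\rangle}{\langle s^2R\rangle},\qquad \E f=[Rf].
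\]
Thus $\E$ is the expectation for a probability measure $\PP$ on $\{0<s<1\}$.

Plane vectors satisfy $(X\wedge X')(Z\wedge Z')=(X\wedge Z)(X'\wedge Z')-(X\wedge Z')(X'\wedge Z)$. We apply this to the means of $Q$, $Q'$, $v^\perp=\Re Q_0$ and $-Rv=-\Im Q_0$. Since $Q\wedge Q'=s^2(AB'-A'B)$, the relation \eqref{com} gives
\begin{equation}\label{star}
[AB'-A'B]=[RA][B']-[RA'][B].
\end{equation}
In particular, with $H(V)=\Im(A\overline B)$,
\begin{equation}\label{herm}
[H(V)]=\Im\big([RA]\,\overline{[B]}\big),\qquad\text{so that}\qquad |[H(V)]|\le[|V|]^2 .
\end{equation}

\subsection{Passage to a real valued angle}
Take $V=V_k$ in \eqref{herm}, with $k=j/n$ small. By \eqref{val}, $|\E e^{ik\theta}|^2=1+o(1)$ as $k\to0$, uniformly in $n$. Fix $k_0$ such that $|\E e^{ij\theta/n}|^2\ge\frac12$ for $|j|\le k_0n$.

For $|\omega|\le\pi n$, the mean of $\cos(j\omega/n)$ over these $j$ is at most $\pi/(k_0|\omega|)$. Hence $\PP\otimes\PP(|\theta-\theta'|\le4\pi/k_0)\ge\frac14$. So some arc of length at most $8\pi/k_0$ has $\PP$-measure at least $\frac14$. Translating $\theta$ by a multiple of $2\pi$ preserves the hypotheses, so we may assume that the center of this arc lies in $[0,2\pi]$.

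Regard $\mu_n$ as a measure on $[0,1]\times[-\pi n,\pi n)$. Take a vague limit on $[0,1]\times\R$ along a subsequence, and let $\mu$ be its restriction to $\{s>0\}$. Then $\mu$ has mass at most $1$ and $\langle s^2R\rangle_\mu>0$.

For $\chi\in C_c^\infty(0,\infty)$, the entropy $Q^\chi=\int\chi(k)Q_k\,dk$ decays rapidly as $|\theta|\to\infty$, uniformly in $s$. By Poisson summation,
\[
\frac1n\sum_j\chi(j/n)Q_{j/n}(s,\theta)=\sum_{l\in\Z}Q^\chi(s,\theta+2\pi nl)=Q^\chi(s,\theta)+o(1)
\]
uniformly for $|\theta|\le\pi n$. So $\mu$ commutes on the $Q^\chi$. Letting $\chi$ concentrate at a point, and then letting that point tend to $0$, we see by bounded convergence that $\mu$ commutes on $\{Q_k\}_{k\ge0}$.

It now suffices to show that $\mu$ is a Dirac mass of total mass $1$, since then the subsequence of $\mu_n$ converges narrowly to $\mu$. In the rest of this section $\langle\cdot\rangle$, $[\cdot]$, $\E$ and $\PP$ refer to $\mu$.

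\subsection{Exponential moments}
\begin{lemma}\label{mom}
One has $[\,|e^{ik\zeta}|^2]<\infty$ for every $k\in\C$. Moreover, $\mu$ commutes on the family consisting of $Q_0$ and all the entropies \eqref{sep} with $k\in\C\setminus\Z$.
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the interior of the convex set $\{k:[\,|e^{ik\zeta}|^2]<\infty\}$. Since $\Im\zeta\ge0$, we have $\mathcal S+[0,\infty)\subset\mathcal S$. Once we know that $0\in\mathcal S$, analytic continuation from $k\ge0$ shows that $\mu$ commutes on $\{Q_k\}_{k\in\mathcal S\cap\C'}$.

\emph{A positive combination.} Write $H(V_k)=|e^{ik\zeta}|^2I_k(s)$, where $I_k=\Re(F_k\overline{G_k})$. Then $I_k(0)=1$, and $I_k(1)=-|F_k(1)|^2\Re k$ by \eqref{val}. If $k$ is imaginary, the Wronskian of $a$ and $\bar a$ in \eqref{sep} is constant, so $I_k=R$.

Fix $k_*\in\C'$ with $p:=-\Re k_*\ge0$. The holomorphic function $k\mapsto F_k(1)$ is not identically zero, so $I_{k_*+p+p'}(1)<0$ for some $p'>0$. Therefore
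\[
I_{k_*}+C's^{2p}\big(I_{k_*+p}-\ve s^{2p'}I_{k_*+p+p'}\big)>0\quad\text{on }[0,1],
\]
if first $\ve$ is small and then $C'$ is large. Thus there are real $c_1,c_2,c_3$, numbers $p_1,p_2,p_3\ge0$, and a neighborhood $U$ of $k_*$ such that
\begin{equation}\label{pos}
\sum_jc_js^{2p_j}I_{k+p_j}(s)\ge c_0>0\qquad\text{for }s\in[0,1],\ k\in U .
\end{equation}

\emph{Claim.} Suppose that either $k=k_*=0$, or $0\in\mathcal S$ and $k\in U\cap\mathcal S$. Then $\mathcal S$ contains a disc about $k$ whose radius does not depend on $k$.

Let $\partial^\eta$ be the forward difference quotient in $k$ with step $\eta>0$. Put $z=(e^{i\eta\zeta}-1)/\eta$, so that $|z|\le\min(|\zeta|,2/\eta)$. Writing $V_k=e^{ik\zeta}\hat V_k$, we have
\[
(\partial^\eta)^nV_k=e^{ik\zeta}\big(z+e^{i\eta\zeta}\partial^\eta\big)^n\hat V_k .
\]
If $U$ and $n\eta$ are small, Cauchy's estimates give $|(\partial^\eta)^l\hat V_{k+p_j}|\le C^{l+1}l!$ for $l\le n$. Hence the pairs $V^{(j)}=(\partial^\eta)^nV_{k+p_j}$ satisfy
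\[
\big|V^{(j)}-z^nV_{k+p_j}\big|\le C|e^{ik\zeta}|\sum_{l=1}^n(Cn)^l|z|^{n-l}.
\]

Let $N$ be a large constant, and put $f=|e^{ik\zeta}||z|^n1_{|z|>Nn}$. Note that $[f^2]<\infty$. On $\{|z|>Nn\}$ the right side above is at most $Cf/N$. On $\{|z|\le Nn\}$ we have $|V^{(j)}|\le C(Nn)^n|e^{ik\zeta}|$. Apply \eqref{herm} to each $V^{(j)}$ and use \eqref{pos}. This gives
\[
[f^2]\le C(Nn)^{2n}[\,|e^{ik\zeta}|^2]+C[f]^2,\qquad\text{where}\quad [f]^2\le[f^2]\,[1_{|\zeta|>N}].
\]
For $N$ large, independently of $n$, $\eta$ and $k$, the last term is absorbed. Letting $\eta\to0$, Fatou's lemma yields
\[
[\,|e^{ik\zeta}|^2|\zeta|^{2n}]\le C(Nn)^{2n}[\,|e^{ik\zeta}|^2]\qquad(n\ge1).
\]
So $[\,|e^{ik\zeta}|^2e^{d|\zeta|}]<\infty$ for some $d>0$ depending only on $N$. This proves the claim.

The claim shows first that $0\in\mathcal S$. It then shows that $\mathcal S$ is relatively closed in the connected set $\C'\cap\{\Re k\le0\}$. Hence $\mathcal S$ contains this set, and so $\mathcal S=\C$.

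Finally, for $k\notin\Z$ the pairs $V_k$ and $\overline{V_{-\bar k}}$ are both of the form \eqref{sep}, with $a\sim s^k$ and $a\sim s^{-k}$ as $s\to0$. They therefore span the solutions \eqref{sep}.
\end{proof}

\subsection{Reduction to a point}
We use twice the following consequence of the comparison principle. Let $\Lambda$ be continuous and increasing with $\Lambda(0)=0$, and let
\begin{equation}\label{ric}
z'=k(\Lambda^2-z^2),\qquad z(0)=0 .
\end{equation}
Then $z$ is nondecreasing, $0\le z\le\Lambda$, and $z\to\Lambda$ locally uniformly as $k\to+\infty$.

Let $s_0$ be the essential infimum of $s$ under $\PP$.

\begin{lemma}\label{sub}
If $s_0<s_*$, then $\PP$ is a Dirac mass.
\end{lemma}

\begin{proof}
Let $k\to+\infty$ through nonintegers, and take $a$ in \eqref{sep} with $a=1$, $a_\sigma=0$ at $\sigma=0$.

For $s>s_*$, the quantity $a^2+a_\sigma^2/(k^2|\K|)$ is nonincreasing, so $|a|\le1$. Since $|\K|\,d\sigma\le d(1/R)$, also $|B|\le k$ there.

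For $s<s_*$, the function $z=-a_\sigma/(ka)$ solves \eqref{ric} in the variable $-\sigma$, with $\Lambda=\sqrt\K\le1$. Thus $a$ is decreasing, and $a(s)/a(s')$ grows exponentially in $k$ for fixed $s<s'\le s_*$. In this region $(A,B)=ae^{ik\theta}(1,iRz)$.

Let $\E'$ be $\E$ restricted to $\{s<s_*\}$. Then \eqref{herm} becomes
\begin{equation}\label{subeq}
\E'(za^2)=\Re\Big(\E'(ae^{ik\theta})\,\overline{\E'(zae^{ik\theta})}\Big)+O(k)(1+\E'a).
\end{equation}
The norm $\|a\|=(\E'a^2)^{1/2}$ grows exponentially, and $a(s_1)=o(\|a\|)$ for each $s_1\in(s_0,s_*)$. Hence
\[
\E'(za^2)\ge\big(\sqrt{\K(s_1)}-o(1)\big)\|a\|^2,\qquad \E'a\le\big(\PP(s<s_1)^{1/2}+o(1)\big)\|a\|.
\]
By \eqref{subeq}, $\PP(s<s_1)\ge\sqrt{\K(s_1)}$. Letting $s_1\downarrow s_0$ gives $\PP(s=s_0)>0$, and in particular $s_0>0$.

Now divide \eqref{subeq} by $z(s_0)a(s_0)^2$. We get
\[
\PP(s=s_0)=|\E(1_{s=s_0}e^{ik\theta})|^2+o(1).
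\]
So $\PP(s=s_0)=1$ and $|\E e^{ik\theta}|\to1$. Averaging in $k$ gives $\PP\otimes\PP(\theta=\theta')=1$.
\end{proof}

For the supersonic case put $\sigma_1=\sigma(1)$, and on $[0,\sigma_1)$ let $\Lambda=\sqrt{-\K}$ and $W=\int_0^\sigma\Lambda$. The function $W$ is bounded. For $\kappa>0$ let $a_\kappa$ solve $a''=\kappa^2\Lambda^2a$ with $a(0)=1$, $a'(0)=0$, where primes denote $d/d\sigma$. Then $z_\kappa=a_\kappa'/(\kappa a_\kappa)$ solves \eqref{ric} with $k=\kappa$. Two further solutions of the same linear equation are
\[
\tilde a_\kappa=a_\kappa\Big(1-\frac1{2\sigma_1}\int_0^\sigma a_\kappa^{-2}\Big)\in[\tfrac12a_\kappa,a_\kappa],\qquad d_\kappa=a_\kappa\int_\sigma^{\sigma_1}a_\kappa^{-2}\in(0,\sigma_1].
\]
The function $d_\kappa$ is convex and decreases to $0$ at $\sigma_1$, so $d_\kappa'$ is bounded. By Lemma \ref{mom}, we may use the three pairs
\[
(A_1,B_1)=e^{\kappa\theta}\Big(\tilde a_\kappa,\frac{R\tilde a_\kappa'}\kappa\Big),\quad (A_2,B_2)=e^{2\kappa\theta}\Big(a_{2\kappa},\frac{Ra_{2\kappa}'}{2\kappa}\Big),\quad (A_3,B_3)=e^{-\kappa\theta}\Big(d_\kappa,-\frac{Rd_\kappa'}\kappa\Big).
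\]
The third pair vanishes at $s=1$.

\begin{lemma}\label{sup}
If $s_0\ge s_*$, then $\PP$ is a Dirac mass.
\end{lemma}

\begin{proof}
For $s<1$ let $m_j=B_j/(RA_j)$. Then
\[
m_1=z_\kappa-\frac1{2\sigma_1\kappa a_\kappa\tilde a_\kappa},\qquad m_2=z_{2\kappa}\le\Lambda .
\]
Also $m_3'=\kappa(m_3^2-\Lambda^2)$, and $m_3\to\infty$ at $\sigma_1$. If $m_3\le\Lambda$ at some point, then $m_3$ would stay bounded beyond that point. Hence $m_3>\Lambda\ge m_2$.

Put $Z_j=[B_j]/\E A_j$. By \eqref{star},
\[
Z_l-Z_j=\frac{[A_jB_l-A_lB_j]}{\E A_j\,\E A_l}.
\]
The integrand equals $RA_jA_l(m_l-m_j)$ for $s<1$, and is continuous up to $s=1$. Thus $Z_2\le Z_3$. Next, $\tilde a_\kappa'd_\kappa-\tilde a_\kappa d_\kappa'\le1$ and $\tilde a_\kappa'\ge-1/(2\sigma_1)$. So
\[
A_1A_3(m_3-m_1)=-(\tilde a_\kappa d_\kappa'+\tilde a'_\kappa d_\kappa)/\kappa\le2/\kappa .
\]
Consequently
\begin{equation}\label{up}
Z_2-Z_1\le Z_3-Z_1\le\frac{2}{\kappa\,\E A_1\,\E A_3}.
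\end{equation}

We claim that $m_2-m_1\ge e^{-o(\kappa)}$ uniformly on $[0,\sigma_1)$ as $\kappa\to\infty$. Indeed,
\[
\big(a_\kappa a_{2\kappa}(z_{2\kappa}-z_\kappa)\big)'=\kappa a_\kappa a_{2\kappa}(\Lambda^2-z_\kappa z_{2\kappa})\ge\tfrac12a_\kappa a_{2\kappa}z_\kappa'\ge0 .
\]
Fix $\ve>0$. Where $W\le\ve$, this gives $m_2-m_1\ge z_\kappa-m_1\ge e^{-2\kappa\ve}/(2\sigma_1\kappa)$. Where $W(\sigma)>\ve$, choose $\sigma'<\sigma''$ with $W(\sigma')=W(\sigma)-\ve$ and $W(\sigma'')=W(\sigma)-\ve/2$. Integration gives, for large $\kappa$,
\[
(z_{2\kappa}-z_\kappa)(\sigma)\ge\tfrac12e^{-3\kappa\ve}\big(z_\kappa(\sigma'')-z_\kappa(\sigma')\big)\ge c_\ve e^{-3\kappa\ve}.
\]
Here we used that $z_\kappa\to\Lambda$ locally uniformly and that $\Lambda$ is strictly increasing. This proves the claim.

Let $\varrho=\theta+W$. By dominated convergence, $a_\kappa=e^{\kappa W+o(\kappa)}$ uniformly. The claim and Chebyshev's correlation inequality therefore give
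\[
Z_2-Z_1\ge e^{-o(\kappa)}\frac{\E e^{3\kappa\varrho}}{\E e^{\kappa\varrho}\,\E e^{2\kappa\varrho}}\ge e^{-o(\kappa)} .
\]
On compact subsets of $\{s<1\}$ we have $A_1\ge e^{\kappa\varrho-o(\kappa)}$ and $A_3\ge e^{-\kappa\varrho-o(\kappa)}$. If $\varrho$ were not $\PP$-a.e.\ constant, then $\E A_1\,\E A_3$ would grow exponentially, contradicting \eqref{up}. So $\theta+W$ is constant. The symmetry $(\theta,B)\mapsto(-\theta,-B)$ shows that $\theta-W$ is constant too.
\end{proof}

By Lemmas \ref{sub} and \ref{sup}, the restriction of $\mu$ to $\{s<1\}$ is a point mass, of some mass $m>0$. Continue $d_\kappa$ to $\sigma<0$ as a solution of $d''=-\kappa^2\K d$. As $\kappa\to0$ it tends to $\sigma_1-\sigma$. So for small $\kappa$ we have $A_3\ne0$ at this point.

Both $A_3v^\perp-B_3v$ and $-Rv$ vanish at $s=1$, and their wedge product is $s^2RA_3$. Hence \eqref{com} gives $m=m^2$. Thus $m=1$, and Proposition \ref{P3} is proved. \qed

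\section{Proof of Theorem \ref{T1}}\label{S6}

\subsection{Solvability of the viscous problem}
Take $\fa_0=\lambda^{-2}$, which corresponds to constant viscosity in $\Omega$. Let $\Phi_\flat=\frac12\min(\min\Phi_{bd},h(\inf b))$.

\begin{lemma}\label{visc}
There is $\tau_0$ with the following property. For $\tau\ge\tau_0$ and small $\nu$, there are $\delta>0$ and a solution of \eqref{V}, \eqref{BC} with
\[
\sB=\Phi-\vp/\tau,\qquad\Delta\Phi=\lambda^2(\rho-b),\qquad u_1=\lambda g\ \text{on }\Gamma_L,\qquad h(\rho)=\Phi_\flat\ \text{on }\Gamma_0 .
\]
These solutions satisfy the hypotheses of Theorem \ref{T2}. Moreover $\Phi$ is bounded in every $W^{2,p}$, $\vp>0$ off $\Gamma_0$, $\sB\ge\Phi_\flat$, and $\lambda g\le s_*\ell$ on $\Gamma_L$.
\end{lemma}

\begin{proof}
By even reflection across $\Gamma_w$ we work on the cylinder $(0,L)\times(\R/2\Z)$. There $\lambda g$ is Lipschitz, so we can fix $\hat g\in C^{1,1}$ which vanishes near $\Gamma_0$ and has $\partial_1\hat g=\lambda g$ on $\Gamma_L$.

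Step 1. \emph{A linear problem.} For a bounded vector field $\mathbf d$, let $\vp$ be the $W^{2,p}$ solution of
\[
\Delta\vp=\mathbf d\cdot\nabla\vp,\qquad\vp=0\ \text{on }\Gamma_0,\qquad\partial_1\vp=\lambda g\ \text{on }\Gamma_L .
\]
The function $\vp-\hat g$ reflects to a periodic function with bounded Laplacian. So $\nabla\vp$ is log-Lipschitz, with a bound depending only on $\|\mathbf d\|_\infty$ and the data. The maximum principle and Hopf's lemma give $\vp>0$ off $\Gamma_0$ and $u_1>0$ on $\Gamma_0$.

By the similarity principle \cite{Be}, the zeros of $u_1-iu_2$ are isolated and have positive index. Since $u_1>0$ on both boundary circles, the total index is zero. So there are no zeros. By weak-$*$ compactness, $q$ has a positive lower bound when $\mathbf d$ ranges over a bounded set.

Along trajectories of $u$, the function $\vp$ increases at rate $q^2$. Hence each backward trajectory reaches $\Gamma_0$ transversally in bounded time. It is unique, and depends H\"older continuously on its initial point, because $u$ is log-Lipschitz.

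Step 2. \emph{The iteration map.} Let $\Phi^\sharp$ be the maximum of the solution of $\Delta\Phi=-\lambda^2b$ with \eqref{BC}, and let $h(\rho^\sharp)=\Phi^\sharp$. Given $(\mathbf d,\tilde\rho)\in C(\overline\N)^3$, take $\vp$ from Step 1, and solve $\Delta\Phi=\lambda^2(\min(\tilde\rho_+,\rho^\sharp)-b)$ with \eqref{BC}. Then $\Phi\le\Phi^\sharp$, and $\Phi$ is bounded in $W^{2,p}$. Put $\sB=\max(\Phi-\vp/\tau,\Phi_\flat)$.

Define $\rho$ by solving, along trajectories,
\begin{equation}\label{ode}
u\cdot\nabla\log\rho=-w/\fa,\qquad h(\rho)=\Phi_\flat\ \text{on }\Gamma_0 .
\end{equation}
Since $w>0$ when $\rho\ge\rho^\sharp$, we have $0<\rho\le\rho^\sharp$. Set
\[
T(\mathbf d,\tilde\rho)=\Big(\frac{w\,u}{\fa q^2},\ \rho\Big).
\]
For a bounded sequence of arguments, a subsequence of $(\vp,\Phi)$ converges in $C^1$. The trajectories and $\rho$ then converge uniformly, by Step 1. So $T$ is compact and continuous.

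Step 3. \emph{A bound for the speed.} Suppose that $(\mathbf d,\tilde\rho)=\kappa T(\mathbf d,\tilde\rho)$ with $0<\kappa\le1$. Put $\nu'=\nu/\kappa$ and $\ve=\min(\nu',1)$. Then $\nu'\Delta\vp=\frac12q^2+O(1)$, with a constant depending only on the data. The Hopf-Cole transform $Z=\exp(-(\vp-\hat g)/2\nu')$ satisfies
\[
|\Delta Z|\le C\ve^{-1}|\nabla Z|+C\ve^{-2}Z,\qquad\partial_1Z=0\ \text{on }\Gamma_L .
\]
Near $\Gamma_0$ we have $0<Z\le1$, with $Z=1$ on $\Gamma_0$. The boundary gradient estimate at scale $\ve$ gives $|\nabla Z|\le C/\ve$ and $Z\ge\frac12$ within distance $c_0\ve$ of $\Gamma_0$. Elsewhere, reflect $Z$ across $\Gamma_L$ and apply Harnack's inequality and the interior gradient estimate \cite{GT} at scale $\ve$. In both cases $|\nabla Z|\le CZ/\ve$, that is,
\begin{equation}\label{q}
q\le C\max(1,\nu').
\end{equation}
Hence $|\mathbf d|\le C(q+1/\delta)/\nu'$ is bounded independently of $\kappa$. By the Leray-Schauder theorem, $T$ has a fixed point.

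At the fixed point $\Delta\vp=w/\fa$ is H\"older continuous. So $\vp$ is $C^2$ away from $\Gamma_L$, and $\rho$ is locally Lipschitz there. Now \eqref{ode} gives $\Div(\rho u)=0$. Conditions (H1) and (H2) follow from the construction and \eqref{q}. Condition (H3) follows by reflecting $\vp-\hat g$.

Step 4. \emph{Removal of the truncation and choice of $\delta$.} The bound $h(\rho)\le\sB+K_1\nu^2$ used only (H1), (H2) and $\delta\le\nu$. It gives $\rho<b$ on $\{\Phi<\frac32\Phi_\flat\}$ for small $\nu$. By the minimum principle this set is empty. Since $0\le\vp\le C$, for $\tau\ge\tau_0$ we get $\sB=\Phi-\vp/\tau$. By \eqref{data}, enlarging $\tau_0$ also gives $\lambda g\le s_*\ell$ on $\Gamma_L$.

Where $h(\rho)\le\Phi_\flat$ we have $w\le q^2/(2\lambda^2)$. There \eqref{ode} gives $d\log\rho/d\vp\ge-1/(2\nu)$ along trajectories. Thus $\rho\ge c_0e^{-C/\nu}$ for every $\delta$.

Fix $\nu$ and let $\delta\to0$. Along a subsequence, $\vp$ converges in $C^1(\overline\N)$ and $\rho$ converges weakly-$*$. The limit $\vp$ is a nonconstant solution of a uniformly elliptic equation $\Div(\rho\nabla\vp)=0$. It is therefore the real part of a quasiregular map, and its gradient is nonzero a.e.\ \cite{AIM}. So $|\{q<\delta\}|\to0$, and we can choose $\delta$ to satisfy (H4).
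\end{proof}

By Lemma \ref{visc} and Theorem \ref{T2}, a subsequence converges a.e.\ to a weak solution of \eqref{EP}, \eqref{BC}. We fix this subsequence.

\subsection{The current and transonic flows}
Let $\eta=e^{-\vp/T}$ with $T\in(0,\infty]$. We claim that the limit satisfies
\begin{equation}\label{glob}
\int_{\Gamma_L}\eta\lambda g+\frac1{2T}\int_\N\eta q^2\le C_1\big(J^{1/2}+J^{(\gamma-1)/2}\big)+\int_\N\eta q\Big(|\nabla\log\lambda|+C_1(1+|\log s|)|\nabla\sB|\Big).
\end{equation}
Here $C_1$ depends only on $\gamma$, $\Phi_\flat$, and upper bounds for $\Phi^\sharp$, $g$ and $\lambda|_{\Gamma_0\cup\Gamma_L}$.

To prove this, integrate $\Div(\eta\cE)$ for the viscous solution, whose current $J^\nu$ tends to $J$. There is no flux through $\Gamma_w$. On $\Gamma_0$ we have $\theta=0$ and $\cE_1\ge\ell s(\log s-1)\ge-2\ell\sqrt s$. Since $\rho$ is constant there, $\int_{\Gamma_0}\cE_1\ge-C_1\sqrt{J^\nu}$. On $\Gamma_L$, the inequality $-\log\cos\theta\le\theta\tan\theta$ gives
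\[
\cE_1\le\lambda g\big(\log(\lambda g/\ell)-1-\Psi(r)\big)\le\lambda g\big(-1+Cr^{(\gamma-1)/2}\big).
\]
By H\"older's inequality, the last term integrates to at most $C_1(J^\nu)^{(\gamma-1)/2}$.

In the interior we use \eqref{divE}, \eqref{S}, \eqref{est} and $\cE\cdot\nabla\eta=T^{-1}\eta q^2(1-\log s+\Psi(r))$. In the limit $r=R(s)$, and an integration by parts gives
\[
1-\log s+\Psi(r)=1-r\log s-r\int_0^s\Big(\frac1{R(s')}-1\Big)\frac{ds'}{s'}\ge1-\frac{1-r}2\ge\frac12,
\]
because $(1/R-1)/s^2$ is increasing. This proves \eqref{glob}. Testing the viscous continuity equation with $\vp$ also gives, in the limit,
\begin{equation}\label{kin}
\int_\N\rho q^2\le J\max\vp .
\end{equation}

\begin{proof}[Proof of (a)]
Clearly $J\ge0$. If $J=0$, then \eqref{kin} gives $s\in\{0,1\}$ a.e. So the right side of \eqref{glob} is at most $C\int\eta q^2$. This is impossible for small $T$, because the first term on the left is positive.
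\end{proof}

\begin{proof}[Proof of (d)]
All constants here are independent of $\ve$. With $\xi=x_1-L/2$, we have $c_0\ve\cosh\xi\le\lambda\le\ve\cosh\xi$, $|\nabla\log\lambda|\le C$ and $L\le C|\log\ve|$. The supersolution $\Phi_{bd}+\frac14b\ve^2(\cosh L-\cosh2\xi)$ shows that $\Phi^\sharp\le C$. Hence $\rho\le C$, $q\le C\lambda$ and $\vp\le C$. Evaluating the current near the throat gives $J\le C\ve$. Testing the Poisson equation with $\Phi-\Phi_{bd}$ gives $\|\nabla\Phi\|_{L^2}\le C$.

Suppose that $s\le s_*$ a.e. Then $\rho\ge c_0$, so $\|q\|_{L^2}^2\le C\ve$ by \eqref{kin}. Since $q^2(1+|\log s|)^2\le C\lambda q$, the right side of \eqref{glob} with $T=\infty$ tends to $0$ with $\ve$. The left side is at least $c_0$. This is a contradiction for small $\ve$.

Suppose that $s\ge s_*$ a.e. For $x_1\le1$ we have $q\ge c_0$ and $\vp\le Cx_1$. So $T^{-1}\int\eta q^2\ge c_0$ for $T\le1$. As $T\to0$ the last integral in \eqref{glob} tends to $0$, because $q=0$ a.e.\ on $\{\vp=0\}$. Hence $J\ge c_0$, again a contradiction for small $\ve$.
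\end{proof}

\subsection{Shocks and the exit}
For the viscous solution, define the stream function by $\nabla\psi=\rho u^\perp$, and put $X=\vp+i\psi$. The Jacobian of $X$ is $\rho q^2>0$. On the walls $\psi$ is constant and $\vp$ is increasing. On $\Gamma_0$ and $\Gamma_L$ the function $\psi$ is increasing, with $\vp=0$ on $\Gamma_0$ and $\vp>0$ on $\Gamma_L$. So $X$ is injective on $\partial\N$, and by degree theory on $\overline\N$.

Besides $\cE$ we use $\cF=\theta\rho u-\rho_0\sigma(s)u^\perp$. By \eqref{id},
\[
\Div\cF=\rho_0\big(R(t)-R(s)\big)u\cdot\nabla\theta+O(1)=O(1+Y).
\]
So we may assume that $|\Div\cE|+|\Div\cF|$ converges weakly to a finite measure on $\overline\N$. This measure has finite upper one dimensional density at $\mathcal H^1$-a.e.\ point. Let $x_0$ be such a point, and assume that it is a shock point, or a point as in (c) other than a corner.

\medskip
Step 1. \emph{Blow-up.} Multiply $\vp$ and $\rho$ by constants so that the limits of $\ell$ and $\rho_0$ at $x_0$ are $1$. Rotate coordinates so that the normal is $(1,0)$. Let $\cD$ be the unit disc in case (b), and its left half in case (c).

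Choose $\ve_n\to0$, and then $\nu_n\to0$ fast enough. Put
\[
X_n(x)=\ve_n^{-1}\big(X^{\nu_n}(x_0+\ve_nx)-X^{\nu_n}(x_0)\big).
\]
A subscript $n$ on any other quantity denotes its value at $x_0+\ve_nx$. Then $\Div\cE_n$ and $\Div\cF_n$ are bounded in $L^1(\cD)$. By \eqref{est} and \eqref{S}, $(\Div\cE_n)_-\to0$ in $L^1(\cD)$.

Moreover, $(\rho_n,u_n)$ converges boundedly in measure to the states $(\rho^\pm,u^\pm)$ on $\{\pm x_1>0\}$. In case (c) there is only the $-$ state. So $X_n\to X_\infty$ in $W^{1,4}(\cD)$, where $X_\infty$ is linear on each side. The continuity of $X_\infty$ shows that $u_2$ and $j=\rho u_1>0$ are the same on both sides. Hence $X_\infty$ is bi-Lipschitz. Let $\theta_\infty\in(-\frac\pi2,\frac\pi2)$ be the piecewise constant angle of the limit.

\medskip
Step 2. \emph{The branch of the angle.} We show that $\theta_n\to\theta_\infty$ in measure after subtracting constants $2\pi N_n$, and that $N_n=0$ in case (c).

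By injectivity, the quotient
\[
\frac{X_n(x')-X_n(x)}{X_\infty(x')-X_\infty(x)},\qquad x\ne x'\ \text{in }\overline\cD,
\]
never vanishes. Both maps preserve orientation, so the quotient has a continuous argument $\omega_n(x,x')$, which is symmetric in $x,x'$.

Call $x$ \emph{good} if the quotient is within $\frac12$ of $1$ for all $x'$. By Morrey's inequality and the maximal inequality for $|\nabla(X_n-X_\infty)|^4$, the points that are not good have measure $o(1)$. For good $x$, the function $\omega_n(x,\cdot)$ stays within $\pi/6$ of a single multiple of $2\pi$. By symmetry this multiple is the same for all good points. We normalize it to be $0$.

Let $\Theta_\rho(\theta)$ be the continuous argument of $\rho\cos\theta+i\sin\theta$ with $\Theta_\rho(0)=0$. Then $\partial_2X=u_2+i\rho u_1$ has argument $\frac\pi2-\Theta_\rho(\theta)$. For the limit state, $\Theta_\rho(\theta_\infty)$ is the constant $\Theta_\infty=\arg(j+iu_2)$. Letting $x'\to x$ in the $x_2$ direction, we obtain by continuity
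\[
\lim\omega_n(x,x')=\Theta_\infty-\Theta_{\rho_n}(\theta_n-2\pi N_n),
\]
with $N_n\in\Z$ independent of $x$. At good points the left side is at most $\pi/6$ in modulus. Since $\rho_n$ and $e^{i\theta_n}$ converge in measure, so does $\theta_n-2\pi N_n$, with limit $\theta_\infty$.

In case (c), $\psi_n$ increases along $\{x_1=0\}$. So the quotient is never a negative number for pairs of points on this segment. For one fixed such pair $\omega_n\to0$, because $X_n$ converges uniformly and the good points become dense. Hence $|\omega_n|<\pi$ for all such pairs. As $|\theta_n|<\pi/2$ on the segment, $N_n=0$.

Subtracting a constant from $\theta_n$ does not change $\Div\cE_n$ or $\Div\cF_n$. So we may assume that $N_n=0$ in case (b) as well.

\medskip
Step 3. \emph{Convergence in distributions.} Use $X_n=(\vp,\psi)$ as coordinates, and put $K=(\log s-1-\Psi(r))/\rho$ and $\Sigma=\rho_0\sigma(s)$. Then
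\begin{equation}\label{pot}
(\partial_\vp K_n+\partial_\psi\theta_n)\,d\vp d\psi=\Div\cE_n\,dx,\qquad(\partial_\vp\theta_n-\partial_\psi\Sigma_n)\,d\vp d\psi=\Div\cF_n\,dx .
\end{equation}
We have $d\vp d\psi=\rho q^2dx$, and $\rho q^2(|K|+|\Sigma|)$ is bounded. So $K_n$ and $\Sigma_n$ converge in $L^1_{loc}(X_\infty(\cD))$ to their piecewise constant limits.

By \eqref{pot}, $\theta_n$ is locally the sum of three terms: a Calder\'on-Zygmund operator applied to a cut-off of $\Sigma_n-K_n$, first derivatives of Newtonian potentials of functions bounded in $L^1$, and a harmonic function. The first term converges in distributions and, by the weak $(1,1)$ estimate, in measure to the same function. The second is precompact in $L^1_{loc}$. The gradient of the third converges in distributions along a subsequence, hence locally uniformly.

Together with Step 2, this shows that $\theta_n\to\theta_\infty$ in distributions on $X_\infty(\cD)$.

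\medskip
Step 4. \emph{Proof of {\rm(b)}.} With $u_2$ and $j$ fixed, the normal flux $\cE_1$ is the following function of the normal velocity $\xi\ge j$:
\[
E(\xi)=\Re\big((\xi+iu_2)(\log(\xi+iu_2)-1)\big)-\xi\Psi(j/\xi).
\]
Its derivative is $\log(s/t)$, where $s^2=\xi^2+u_2^2$ and $R(t)=j/\xi$. Thus $E'(\xi)$ has the sign of $j-m(\xi)$, where $m(\xi)=\xi R(\sqrt{\xi^2+u_2^2})$.

The function $m$ increases while $\xi$ is below the local sound speed, and then decreases to $0$. In both of our cases, $m=j$ therefore has two roots $\xi_{sub}<\xi_{sup}$. The function $E$ is strictly increasing on $[j,\xi_{sub}]$ and strictly decreasing on $[\xi_{sub},\xi_{sup}]$.

In case (b), these roots are $u_1^\pm$. By Step 3 and \eqref{pot}, the limit satisfies $\partial_\vp K+\partial_\psi\theta\ge0$, which means $E(u_1^+)\ge E(u_1^-)$. Hence $u_1^-=\xi_{sup}$ and $u_1^+=\xi_{sub}$. This proves (b).

\medskip
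Step 5. \emph{Proof of {\rm(c)}.} Now $u_1^-=\xi_{sub}$. Near the origin, $X_\infty(\cD)$ is the half plane $\{\vp<u_2\psi/j\}$. Let $\eta(\vp,\psi)\ge0$ be smooth and supported near the origin, with $\eta(0)>0$. We first show that
\begin{equation}\label{bdry}
\iint_{X_n(\cD)}\theta_n\eta_\psi\to\iint_{X_\infty(\cD)}\theta_\infty\eta_\psi .
\end{equation}

For small $d>0$ let $\chi$ be a smooth function of $(\vp-u_2\psi/j)/d$, equal to $0$ below $-2$ and to $1$ above $-1$. Step 3 applies to $(1-\chi)\eta_\psi$. For the rest put $\Xi=\int_{-\infty}^\vp\chi\eta_\psi\,d\vp'$. For large $n$, on $X_n(\cD)$ this function is supported near the origin in a strip of width $Cd$, and $|\Xi|\le Cd$, $|\Xi_\psi|\le C$. Integrating $\Div(\Xi(X_n)\cF_n)$ over $\cD$ gives
\[
\iint\theta_n\chi\eta_\psi=\iint\Sigma_n\Xi_\psi+\int_{x_1=0}\Xi\,(\cF_n)_1\,dx_2-\int_\cD\Xi\Div\cF_n\,dx=O(d)+o(1),
\]
because $\cF_n$ is bounded on the exit. Letting $d\to0$ proves \eqref{bdry}.

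Integrating $\Div(\eta(X_n)\cE_n)$ and using \eqref{bdry}, we get
\[
\liminf\int_{x_1=0}\eta(X_n)\,(\cE_n)_1\,dx_2\ge E(\xi_{sub})\int_{x_1=0}\eta(X_\infty)\,dx_2 .
\]
On $\{x_1=0\}$ the normal velocity converges uniformly to the normalized value $\bar g\le s_*$ of $(\lambda g)(x_0)$. Since $X_n$ converges uniformly, the tangential velocity and $r_n$ converge weakly-$*$ to $u_2$ and $j/\bar g$. In particular $\bar g\ge j$.

Up to a uniformly small error, $(\cE_n)_1$ is the function $\Re\big((\bar g+iu_2)(\log(\bar g+iu_2)-1)\big)-\bar g\Psi(r)$ evaluated at the tangential velocity and at $r_n$. This function is concave in $(u_2,r)$. Therefore
\[
E(\bar g)\ge E(\xi_{sub}).
\]

It remains to check that $\bar g\le\xi_{sup}$. Put $p=u_2^2/s_*^2<1$. Since the limit state is subsonic, $j\le R(s_*)s_*\sqrt{1-p}$. As $2\beta>1$, Bernoulli's inequality gives
\[
m(s_*)=R(s_*)s_*\Big(1-\frac p{2\beta}\Big)^\beta\ge R(s_*)s_*\sqrt{1-p}\ge j .
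\]
So $\bar g\le s_*\le\xi_{sup}$. On $[j,\xi_{sup}]$ the function $E$ attains its maximum only at $\xi_{sub}$. Hence $\bar g=\xi_{sub}=u_1^-$. This proves (c) and completes the proof of Theorem \ref{T1}. \qed

\end{document}
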